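\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\inte}{int}

\title{Arnold diffusion in a priori chaotic analytic symplectic maps:\\
any dimension, no twist, exceptions of infinite codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let a real-analytic symplectic map have a compact normally hyperbolic manifold $A$ of any dimension, with the spectral gap $\alpha^2\lambda<1$, and a strongly transverse homoclinic manifold. We prove that its small analytic perturbations have orbits drifting along $A$, apart from a closed set of perturbations of infinite codimension. If $A$ has no boundary and the homoclinic manifold covers it, a single orbit accumulates on the whole of $A$. For a two-dimensional cylinder we obtain the theorem of Gelfreich and Turaev without the twist condition.
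\end{abstract}

\section{Introduction}

In Arnold's mechanism of instability \cite{Ar}, an orbit travels along a normally hyperbolic invariant manifold $A$ by making many homoclinic excursions. A system is called \emph{a priori chaotic} when the stable and unstable manifolds of $A$ are transverse already before the perturbation. The effect of one excursion is then described by a scattering map \cite{DLS}, and the drift is modelled by compositions of this map with the inner dynamics \cite{Mo,LC,NP}. The picture suggested by the quasi-ergodic hypothesis is that, for a typical perturbation, nothing in $A$ can stop the drift. This is hardest to establish for analytic maps, where a perturbation aimed at one excursion changes all the others as well.

Gelfreich and Turaev \cite{GT} treated the case where $A$ is a two-dimensional cylinder which persists together with its boundary and carries a twist map. They showed that an open and dense set of analytic perturbations have orbits crossing a given sub-cylinder. Their proof depends on Birkhoff's theorem, by which all obstacles are Lipschitz graphs. It was adapted to billiards in \cite{CT}.

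Other analytic results rely on closeness to an integrable system or to a product. For a priori unstable systems see \cite{GLS,CL,DZ}; a proof for generic a priori stable systems is presented in the preprint \cite{Gu}. The closest work in higher dimension is by Paradela \cite{Pa1}; see also \cite{Pa2}. He considers the direct product of a map with a horseshoe and a map of a closed manifold with a non-degenerate elliptic fixed point. He assumes domination and pinching conditions whose strength depends on the dimension. For an open and dense set of directions of perturbation, and a size of perturbation which is small depending on the direction, he obtains a topologically mixing lamination.

Here we keep the spectral gap and the transversality assumed in \cite{GT}, and assume nothing else about the inner dynamics or the dimension of $A$. We prove that diffusion holds for an open and dense set in a full analytic neighbourhood of the given map. Moreover, the exceptional set has \emph{infinite codimension}: after an arbitrarily small analytic perturbation of any finite-parameter family, \emph{every} member of the family diffuses.

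For example, let $\Phi_*$ be the product of an analytic symplectic map $F$ with an analytic area-preserving map that has a saddle fixed point with a transverse homoclinic orbit. Let $F$ be any such map of a closed connected manifold, and let the saddle be strong enough for (\ref{gap}) below to hold. Then every non-exceptional map near $\Phi_*$ has an orbit accumulating at all points of the continuation of $A$. Or let $F(\varphi,I)=(\varphi+\nabla h(I),I)$ on $\mathbb T^k\times\R^k$, with an arbitrary analytic $h$ and an arbitrary saddle, and fix a ball of actions. Then, for every non-exceptional map near $\Phi_*$, orbits whose action leaves this ball start arbitrarily close to each point of the continuation of $A$.

\section{Setting, hypotheses, and the main result}

Let $(M,\Omega)$ be a real-analytic symplectic manifold, embedded analytically in some $\R^N$. Weinstein's construction identifies a neighbourhood of the diagonal in $M\times M$ with a neighbourhood of the zero section in $T^*M$, analytically and symplectically. For a small function $H$, let $\Psi_H$ be the Hamiltonian map whose graph corresponds to the graph of $dH$. For $M=\R^{2d}$ it is given by $\bar z-z=J\nabla H((z+\bar z)/2)$. Differentiating the definition gives
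\begin{equation}\label{var}
\frac{d}{dt}\Big|_{t=0}\Psi_{H+tG}(z)=\mathsf L(z)\,dG\big(\mathsf m(\Psi_H(z))\big).
\end{equation}
Here $\mathsf L(z)$ is a linear isomorphism and the map $\mathsf m$ is $C^1$-close to the identity. Both are smooth and independent of $G$.

Fix a complexification $M_{\mathbb C}\subset\mathbb C^N$ to which the identification extends (for $\R^{2d}$, take $\mathbb C^{2d}$), and a bounded open set $Q\subset M_{\mathbb C}$. Let $\mathcal X$ be the space of holomorphic maps $Q\to M_{\mathbb C}$ with relatively compact image which restrict to symplectic embeddings $Q\cap M\to M$. It carries the uniform metric. If $\Omega$ is exact, we may also take $\mathcal X$ to consist of the exact maps only. We fix $\Phi_*\in\mathcal X$ and assume the following.

\begin{itemize}
\item[{[H1]}] $\Phi_*$ has a compact connected invariant $C^2$-manifold $A$ of dimension $m\ge2$, possibly with boundary. There is a continuous invariant splitting $T_AM=N^s\oplus TA\oplus N^u$ such that, in suitable norms,
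\begin{equation}\label{gap}
\|D\Phi_*^{\pm1}|_{TA}\|<\alpha,\qquad \|D\Phi_*|_{N^s}\|<\lambda,\qquad \|D\Phi_*^{-1}|_{N^u}\|<\lambda,\qquad \alpha^2\lambda<1 .
\end{equation}
\item[{[H2]}] There is an $m$-dimensional $C^1$-manifold $B\subset W^u(\inte A)\cap W^s(\inte A)\setminus A$. Along $B$, the strong unstable leaves $W^{uu}$ are transverse to $W^s(A)$ and the strong stable leaves $W^{ss}$ are transverse to $W^u(A)$. The projections $\pi^u,\pi^s$ to $A$ along these leaves are injective on $B$.
\end{itemize}
The form $\Omega|_A$ is then non-degenerate \cite[\S5.1]{GT} and defines a volume on $A$. The scattering map is $S=\pi^s\circ(\pi^u|_B)^{-1}$.

Fix a non-empty compact set $D\subset\pi^u(B)$ and an open set $\cE\subset M$ containing the closure of $A\setminus D$. Every $\Phi$ near $\Phi_*$ has a continuation $A_\Phi$ of $A$, which we identify with $A$ by a tubular projection. It is invariant if $\partial A=\emptyset$. Otherwise it is only locally invariant away from the boundary (see Section~\ref{s:codes}). We say that $A$ \emph{persists} if each $\Phi\in\mathcal X$ near $\Phi_*$ has a compact invariant continuation whose boundary depends continuously on $\Phi$. A map \emph{connects} $U$ to $U'$ if some forward orbit starting in $U$ visits $U'$.

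Take $R$ such that $\Phi_*(Q)$ lies in the polydisc of radius $R/2$. For a real power series $H=\sum a_J\zeta^J$ in $N$ variables put $\|H\|=\sum|a_J|R^{|J|}$. We use the random series
\begin{equation}\label{gauss}
H=\sum_J \xi_J\,(2R)^{-|J|}\zeta^J,\qquad \xi_J\ \text{independent standard Gaussians}.
\end{equation}
All moments of $\|H\|$ are finite, and every ball has positive probability. A subset $\cN$ of an open set $\cV\subset\mathcal X$ has \emph{infinite codimension} if, for every $\ell\ge0$ and every Lipschitz family $(\Phi_s)_{s\in[0,1]^\ell}$ in $\cV$, almost every sufficiently small $H$ satisfies
$$\Psi_H\circ\Phi_s\notin\cN\qquad\text{for all } s\in[0,1]^\ell .$$
The case $\ell=0$ shows that $\cV\setminus\cN$ is then dense in $\cV$.

\begin{theorem}[main theorem]\label{main}
Assume {\rm[H1]} and {\rm[H2]}. There are a neighbourhood $\cV$ of $\Phi_*$ in $\mathcal X$ and a relatively closed set $\cN\subset\cV$ of infinite codimension such that every $\Phi\in\cV\setminus\cN$ has the following properties.
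\begin{enumerate}
\item[(a)] Suppose $D=A$, so that $\partial A=\emptyset$. Given any sequence of open sets meeting $A_\Phi$, some orbit visits them in the given order. In particular, the $\omega$-limit set of some orbit contains $A_\Phi$.
\item[(b)] Suppose $D\ne A$. Then $\Phi$ connects every open set meeting $A_\Phi$ to $\cE$.
\item[(c)] Suppose that the maps are exact, $A$ is a two-dimensional cylinder, $D$ is an essential sub-cylinder, and $\Phi_*|_A$ and $S|_D$ are homotopic to the inclusions. Let $\cE$ be the union of disjoint neighbourhoods $\cE^\pm$ of the closures of the two components of $A\setminus D$. Then $\Phi$ connects $\cE^-$ to $\cE^+$, and $\cE^+$ to $\cE^-$.

If, in addition, $A$ persists, let $\gamma^-,\gamma^+\subset D$ be any two disjoint essential simple closed curves on the invariant cylinder of $\Phi$. Then $\Phi$ connects every neighbourhood of $\gamma^-$ to every neighbourhood of $\gamma^+$.
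\end{enumerate}
\end{theorem}

\begin{remark}
The main theorem of \cite{GT} follows from the last assertion, with $D$ slightly larger than the sub-cylinder $\bar A$ of that paper. Neither the twist condition nor the auxiliary invariant cylinder $\hat A$ is needed.
\end{remark}

\begin{remark}
Conclusion (a) can fail robustly when $A$ has boundary. In the last example of the Introduction take $k=1$, $h=0$, and perturb by $I\mapsto I+\varepsilon\sin\varphi$. On orbits starting near $\varphi=\pi/2$ the action increases until they leave the bounded domain of the map, and the same holds for all nearby maps. The theorem gives no estimate of the diffusion time. We do not know whether the gap $\alpha^2\lambda<1$ can be weakened.
\end{remark}

The proof is organised as follows. In Section~\ref{s:est} we attach a scattering map $S_b$ to each finite set $b$ of excursion times. In Section~\ref{s:shad} we show that the only obstacles to diffusion are compact sets invariant under all these maps. We do not try to describe such sets. Instead we prove in Section~\ref{s:rand} that, almost surely, compositions of the $S_b^{\pm1}$ move any two nearby points of an obstacle independently, with an error smaller than any power of their distance. In Section~\ref{s:trans} we show that this property excludes the obstacles, and does so robustly.

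Several ingredients have a history. Shadowing by means of recurrence comes from \cite{GT,GLS}, and the frontier argument on the cylinder is in the spirit of Birkhoff and of \cite{LC,KN}. Our near-identity maps are Brin's quadrilaterals \cite{Br}. Linear holonomies and the propagation of density points are used as in \cite{ASV}. The moment estimate is related to the transversality method of \cite{PS,Ts}, and random smooth perturbations of holonomy loops appear in \cite{LZ}. Lemma~\ref{l:stable} is a $C^1$ variant of a stability result of DeWitt and Dolgopyat \cite{DD}.

\section{Estimates for multi-round homoclinic orbits}\label{s:est}

\subsection{Standard facts}

Let $B_0=(\pi^u|_B)^{-1}(D)$ and $\Lambda=A\cup\bigcup_{i\in\mathbb Z}\Phi_*^i(B_0)$. By [H2], the tangent spaces to $W^{ss}$, $\Phi_*^i(B)$ and $W^{uu}$ extend the splitting over $A$ to a continuous invariant splitting $E^s\oplus E^c\oplus E^u$ over the compact set $\Lambda$. It satisfies (\ref{gap}) in an adapted metric. Fix $\beta\in(0,1)$ with $\alpha^{2+\beta}\lambda<1$.

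Call a smooth map $f$ \emph{admissible} if it is $C^4$-close to $\Phi_*$ near $\Lambda$ and has a compact invariant continuation $A_f$ of $A$. The second condition is automatic if $f=\Phi_*$ near $\partial A$. We write $F=f|_{A_f}$. Sums of maps are taken in $\R^N$ and projected back to $M$. We use the following facts from invariant manifold theory \cite{Fe,HPS,PSW}. A manifold with boundary is handled through a locally invariant extension, as in \cite[\S2]{GT}. All bounds are uniform in $f$.

\begin{itemize}
\item[{[F1]}] The maximal $f$-invariant set $\Lambda_f$ in a small neighbourhood of $\Lambda$ has a H\"older continuous invariant splitting $E^s\oplus E^c\oplus E^u$ with the rates (\ref{gap}). Its points have local leaves $W^{ss}_{loc}(z)$, $W^{uu}_{loc}(z)$, which depend continuously in $C^1$ on $(f,z)$.
\item[{[F2]}] The local manifolds $W^{s}_{loc}$, $W^u_{loc}$ of $A_f$ are $C^2$, and the tangent fields of their strong foliations are $C^1$. These objects are determined by the restriction of $f$ to a small neighbourhood $Z$ of $A$. Consider a family $f_t=f+t_1\varphi_1+t_2\varphi_2$ with $\|\varphi_i\|_{C^4(Z)}\le1$ and $\varphi_i=0$ near $\partial A$. The local manifolds, the projections $\pi^{s},\pi^u$ and the map $F$ are $C^{1+\beta}$ jointly in the point and in $t$. (This is the smoothness theorem applied to $(t,z)\mapsto(t,f_t(z))$.)
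\item[{[F3]}] If a $C^1$-disc of dimension $\dim E^u$ meets $W^s_{loc}$ transversally at a point of $W^{ss}_{loc}(y)$, then its $i$-th image contains a disc whose $C^1$-distance to $W^{uu}_{loc}(F^iy)$ tends to zero.
\end{itemize}
At a point of $\Lambda_f$ homoclinic to $A_f$, the growth rates give $TW^s=E^s\oplus E^c$ and $TW^u=E^c\oplus E^u$. So all such points are strongly transverse.

\subsection{Codes, scattering maps, and saturated sets}\label{s:codes}

Let $d_0=\dist(B_0,A)$. Take $Z$ and the radius $\varepsilon_0$ of the local leaves so small that $Z\cup f(Z)$ lies within $d_0/4$ of $A$, and the local leaves through $A_f\setminus D$ lie in $\cE$. We then choose, in this order: a small $\varepsilon_1<d_0/10$, a large integer $L_0$, a small $\varepsilon_2<\varepsilon_1$, a small neighbourhood $\cE_0\subset\cE$ of $\partial A$, a large integer $L>4L_0$, the allowed distance from $f$ to $\Phi_*$, and finally $\cV$.

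Let $\chi$ be a smooth function equal to $0$ near $\partial A$ and to $1$ outside $\cE_0$. For $\Phi\in\cV$ the map $\hat\Phi=\Phi_*+\chi(\Phi-\Phi_*)$ is admissible, and we define $A_\Phi=A_{\hat\Phi}$. If $\partial A=\emptyset$, then $\hat\Phi=\Phi$.

A \emph{code} is a finite set $b\subset L\mathbb Z$. An orbit $(z_i)_{i\in\mathbb Z}$ of $f$ is a \emph{$b$-orbit} if
\begin{equation}\label{code}
\begin{array}{ll}
\dist(z_i,\Phi_*^{i-t}(B_0))<\varepsilon_2&\text{ when } t\in b,\ |i-t|\le L_0,\\[2pt]
\dist(z_i,A)<\varepsilon_1&\text{ for all other } i.
\end{array}
\end{equation}
Such orbits lie in $\Lambda_f$. The orbit \emph{starts} at $x\in A_f$ if $z_i\in W^{uu}_{loc}(F^ix)$ for all large negative $i$. It \emph{ends} at $y$ if $z_i\in W^{ss}_{loc}(F^iy)$ for all large positive $i$.

\begin{lemma}\label{l:close}
Let a $b$-orbit $z$ and a $b'$-orbit $z'$ start at the same point, and let $b,b'$ coincide on $(-\infty,T+L_0]$. Then, for $i\le T$, the point $z'_i$ lies in $W^{uu}_{loc}(z_i)$ at leaf distance at most $\frac12\varepsilon_0\lambda^{T-i}$. The time-reversed statement holds for orbits that end at the same point.
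\end{lemma}

\begin{proof}
Let $\Gamma$ be $A$ or one of the sets $\Phi_*^j(B_0)$, $|j|\le L_0$, and let $C$ bound $\|Df\|$. For $\Phi_*$, a strong unstable disc of radius $C\varepsilon_0$ centred on $\Gamma$ meets $\Gamma$ only at its centre. For $\Gamma\neq A$ this is the injectivity of $\pi^u|_B$. By [F1] and compactness, two points of $\Lambda_f$ at leaf distance at most $C\varepsilon_0$, both close enough to $\Gamma$, are at leaf distance less than $\varepsilon_0/2$. For small $\varepsilon_1,\varepsilon_2$, induction on $i$ therefore keeps the leaf distance below $\varepsilon_0/2$ up to $i=T$. Now iterate backwards.
\end{proof}

In particular, at most one $b$-orbit starts, or ends, at a given point. Put $S_b(x)=y$ if $x,y\in\inte A_f$ and a $b$-orbit starts at $x$ and ends at $y$. This partially defined map is injective.

Let $b\subset[-T+L,T-L]$. Parametrise $W^u_{loc}$ near $z_{-T}$ by $(v,u)$, where $v$ is the $\pi^u$-projection and $u$ is a coordinate on the leaf. The condition $f^{2T}(v,u)\in W^s_{loc}$ is an equation for $u$. Its $u$-derivative has a uniformly bounded inverse, because $E^u$ is invariant, expanded, and uniformly transverse to $E^s\oplus E^c$. If $u(v)$ is its solution, then
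\begin{equation}\label{Sb}
S_b(x)=F^{-T}\pi^sf^{2T}(v,u(v)),\qquad v=F^{-T}x .
\end{equation}
Hence $S_b$ is a $C^1$-embedding of an open set, and it persists and varies continuously in $C^1$ with $f$.

\begin{lemma}\label{l:ext}
Let $K\subset D$ be compact, $F(K)=K$, and $b=\{t_1<\dots<t_l\}$. Put $b_r=\{t_1,\dots,t_r\}$. Suppose that $K\subset\dom S_{b_r}$ and $S_{b_r}(K)\subset K$ for all $r<l$. Then $K\subset\dom S_b$, and the $b$-orbits starting in $K$ satisfy {\rm(\ref{code})} with $\varepsilon_1/2$, $\varepsilon_2/2$. On $K$ the map $F^{t_l}S_b$ is uniformly close to $SF^{t_l}S_{b_{l-1}}$. If also $S_b(K)\subset K$, these orbits stay at a fixed positive distance from $\cE_0$.
\end{lemma}

\begin{proof}
Let $z^0$ be the orbit of $y_0=x\in K$. Suppose the $b_{r-1}$-orbit $z^{r-1}$ starting at $x$ has been constructed. It ends at some $y_{r-1}\in K$. Put $t=t_r$, and take $p\in B_0$ with $\pi^u(p)=F^ty_{r-1}$.

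By Lemma~\ref{l:close}, the point $z^{r-1}_{t-L_0}$ is $O(\lambda^{L-2L_0})$-close to $F^{t-L_0}y_{r-1}$. So its local unstable leaf is $C^1$-close to the leaf of $\Phi_*$ that contains $\Phi_*^{-L_0}(p)$. By [H2], the image of this leaf under $f^{2L_0}$ meets $W^s_{loc}$ near $\Phi_*^{L_0}(p)$. We obtain an orbit $z^r$ starting at $x$ and ending at a point $y_r$, with $F^ty_r$ close to $\pi^s(p)\in\inte A$. It satisfies
$$
\begin{array}{ll}
|z^r_i-z^{r-1}_i|\le C\lambda^{t-i}&(i\le t-L_0),\\[2pt]
|z^r_i-\Phi_*^{i-t}(p)|\le\varepsilon_2/4&(|i-t|\le L_0),\\[2pt]
|z_i^r-F^iy_r|\le C\lambda^{i-t}&(i\ge t+L_0),
\end{array}
$$
with $C$ independent of $L_0$ and $L$. Summing the first bound over the successive steps, we see that the errors in the first line of (\ref{code}) are at most $\varepsilon_2/4+C\lambda^{L-L_0}$. At every other time $z^r_i$ is $C\lambda^{L_0}$-close to one of the points $F^iy_0,\dots,F^iy_r$. This completes the induction and proves all the assertions.
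\end{proof}

A non-empty compact set $K\subset D$ is \emph{saturated} if $F(K)=K$ and, for every code $b$, we have $K\subset\dom S_b$ and $S_b(K)=K$. Lemma~\ref{l:ext} has two consequences.

First, the orbits involved avoid $\cE_0$. Hence all admissible maps equal to $\Phi$ outside $\cE_0$ have the same saturated sets. We call them the saturated sets of $\Phi$.

Second, because of the margin in (\ref{code}), limits of these $b$-orbits are $b$-orbits. Hence, if $\Phi_n\to\Phi$, every Hausdorff limit of saturated sets of $\Phi_n$ is saturated for $\Phi$.

\subsection{Derivatives of the scattering maps}

\begin{lemma}\label{l:crude}
Let $x$ belong to a saturated set of $f=\hat\Phi$, let $b\subset[-T+L,T-L]$, and let $z$ be the $b$-orbit starting at $x$. Consider perturbations $f+\varphi$ with $\varphi=0$ near $\partial A$. The maps $S_b^{\pm1}$ are defined on the $e^{-CT}$-neighbourhood of $x$ whenever $\|\varphi\|_{C^4}\le e^{-CT}$. They are jointly $C^{1+\beta}$ in the sense of {\rm[F2]}, with norm at most $e^{CT}$. The derivative of $S_b(x)$ in the direction $\varphi$ is
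\begin{equation}\label{first}
\sum_{-T<i\le T}P_i\,\varphi(z_{i-1})+O\big(e^{CT}\|\varphi\|_{C^4(Z)}\big).
\end{equation}
Each linear map $P_i$ is onto, and both $P_i$ and a right inverse of it have norm at most $e^{CT}$.
\end{lemma}

\begin{proof}
The equation for $u$ and all the other maps in (\ref{Sb}) have $C^{1+\beta}$-norm at most $e^{CT}$. The first assertions follow from the implicit function theorem, after increasing $C$.

The perturbation enters (\ref{Sb}) through the local objects of [F2], which gives the error term, and through $f^{2T}$. With the local objects frozen, the variation of the orbit satisfies $\dot z_i=Df\,\dot z_{i-1}+\varphi(z_{i-1})$, with $\dot z_{-T}\in E^u$ and $\dot z_T\in E^s\oplus E^c$. Taking central components, we see that $P_i$ is the projection to $E^c(z_i)$ followed by the isomorphism $D(F^{-T}\pi^sf^{T-i})|_{E^c}$.
\end{proof}

The next bound does not deteriorate with the length of the code. For $z,z'\in\Lambda_f\cap W^s(A_f)$ on one local strong stable leaf, put
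$$\cH^s_{zz'}=(D\pi^s|_{E^c(z')})^{-1}\circ D\pi^s|_{E^c(z)} .$$
Define $\cH^u_{zz'}$ symmetrically.

\begin{lemma}\label{l:hol}
There are $C,c>0$ such that $|\cH^{s}_{zz'}v-v|\le C|z-z'|^c|v|$. If $f$ is symplectic along the forward orbits of $z$ and $z'$, then $\cH^s_{zz'}$ preserves $\Omega$. The symmetric statements hold for $\cH^u$.
\end{lemma}

\begin{proof}
Let $d=|z-z'|$, so that $|z_i-z_i'|\le C\lambda^id$. The action of $Df^{-1}$ on the Grassmannians contracts by the factor $\alpha\lambda$ near $E^s$ and near $E^s\oplus E^c$. Hence these subspaces at $z_i$ and at $z_i'$ are $C\lambda^id$-close.

Identify $(E^s\oplus E^c)/E^s$ with the orthogonal complement of $E^s$ in $E^s\oplus E^c$. Let $I_i$ be the orthogonal projection from this space at $z_i$ to the one at $z_i'$. Let $\mathsf A_i,\mathsf A_i'$ be the maps induced on the quotients by $Df^i(z)$, $Df^i(z')$. Consecutive terms of the sequence $(\mathsf A'_i)^{-1}I_i\mathsf A_i$ differ by at most $C(\alpha^2\lambda)^id$. So it converges to $I_0+O(d)$.

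On the quotients, $\cH^s_{zz'}=(\mathsf A_i')^{-1}\cH^s_{z_iz_i'}\mathsf A_i$. For large $i$ both points lie in $W^s_{loc}$, where the foliation has a $C^1$ tangent field, so $\cH^s_{z_iz_i'}=I_i+O(\lambda^i)$. Thus the limit above is the map induced by $\cH^s_{zz'}$. Lifting it to the H\"older continuous bundle $E^c$ gives the estimate.

In the symplectic case, $\alpha\lambda<1$ implies $\Omega(E^s,E^s\oplus E^c)=0$, so $\Omega$ descends to the quotients. It is preserved by $\mathsf A_i,\mathsf A_i'$ and changed by $O(\lambda^i)$ under $I_i$. Since $\alpha^{2i}\lambda^i\to0$, the limit preserves it.
\end{proof}

\section{Shadowing and the obstacles to diffusion}\label{s:shad}

We can now define the exceptional set. If $D\ne A$, let $\cN$ be the set of $\Phi\in\cV$ that have a saturated set. If $D=A$, let $\cN$ be the closure in $\cV$ of the set of maps that have a saturated set of positive volume other than $A$. In both cases $\cN$ is closed in $\cV$. In this section we prove (a)--(c) for $\Phi\notin\cN$.

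\begin{lemma}\label{l:shad}
Let $f$ be admissible and equal to $\Phi$ outside $\cE_0$. Let $U$ be an open set meeting $W^s_{loc}$. Suppose that either $f$ is symplectic, or $f$ does not connect $U$ to $\cE$. Then there is a compact set $P\supset U\cap A_f$ of positive volume in $A_f$ such that:
\begin{enumerate}
\item for $x\in P$, the leaf $W^{uu}_{loc}(x)$ is a $C^1$-limit of discs contained in $f^i(U)$, with $i\to\infty$;
\item $F(P)=P$, and $S_b(P\cap\dom S_b)\subset P$ for all $b$;
\item if $P\subset D$, then $P$ is saturated.
\end{enumerate}
If $f$ does not connect $U$ to $\cE$, then $P\subset D$.
\end{lemma}

\begin{proof}
Let $P_0$ be the set of $x\in A_f$ such that $W^{ss}_{loc}(x)$ meets the closure of the forward orbit of $U$. It is compact, and $F(P_0)\subset P_0$. If $U$ is not connected to $\cE$, then $P_0\subset D$. So in either case $F$ preserves volume on $P_0$, and almost every point of $P_0$ is recurrent.

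Let $P_1\subset P_0$ be the compact set of points with property 1, and let $P$ be the support of the volume restricted to $P_1$. By [F3], $P_1$ contains all recurrent points of the non-empty open set $\pi^s(U\cap W^s_{loc})$. Hence $P$ contains this set. Next, $F(P)$ is a compact subset of $P$ of the same volume, so $F(P)=P$.

Let $x\in P\cap\dom S_b$, and let $T$ be large. Apply property 1 at $F^{-T}x$ and iterate $2T$ times. We find that a disc transverse to $W^s_{loc}$ at a point of $W^{ss}_{loc}(F^TS_bx)$ is also a limit of discs in the images of $U$. Thus $F^TS_bx\in P_0$, and by [F3] this point lies in $P_1$ if it is recurrent. Since $S_b$ is a $C^1$-embedding, $S_bx\in P$ for almost every such $x$. By continuity this holds for all of them.

Finally let $P\subset D$. Lemma~\ref{l:ext} and induction on the length of $b$ give $P\subset\dom S_b$, and show that the corresponding orbits avoid $\cE_0$. By Lemma~\ref{l:hol}, the injective map $S_b$ preserves volume on $P$. Hence $S_b(P)=P$.
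\end{proof}

\begin{proof}[Proof of (a) and (b)]
In case (b) there are no saturated sets, so $\hat\Phi$ connects $U$ to $\cE$. Up to its first visit to $\cE$, an orbit of $\hat\Phi$ is an orbit of $\Phi$.

In case (a) we get $P=A$ for every open set $U$ meeting $W^s_{loc}$. By property 1, if $U'$ is open and meets $A_\Phi$, then $\Phi^i(U)\cap U'$ meets $W^s_{loc}$ for some $i>0$. Choose an open set that meets $W^s_{loc}$ and has compact closure in this intersection, and repeat. The preimages of these closures are nested, and any common point has the required itinerary.
\end{proof}

\begin{proof}[Proof of (c)]
Let $f$ be an exact symplectic admissible map equal to $\Phi$ outside $\cE_0$. Its scattering maps are exact symplectic \cite[\S5.1]{GT}. Say that $\gamma^-$ lies below $\gamma^+$ in $A_f$, and let $P$ correspond to a neighbourhood $U$ of $\gamma^-$. We claim that $P$ meets $\gamma^+$.

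Suppose it does not. In the open annulus $\inte A_f$, let $P^-$ be the component of $P$ containing $\gamma^-$. Let $V$ be the component of the complement of $P^-$ containing $\gamma^+$. Then $V$ is an open annulus containing the upper end, its complement is connected, and $K=\partial V$ is a continuum in $P^-\cap D$. Put $K'=\partial\overline V$, a non-empty compact subset of $K$.

Let $g$ be an exact symplectic embedding of a neighbourhood of $K$, homotopic to the inclusion, with $g(K)\subset P$. We show that
\begin{equation}\label{front}
g(K)\subset K,\qquad g(K')=K'.
\end{equation}
Take a smooth essential curve $\gamma\subset V$ such that the closure of the part $V_\gamma$ of $V$ below $\gamma$ lies in the domain of $g$. Since $g$ preserves the orientation and the class of $\gamma$, the set $g(V_\gamma\cup K)$ lies below $g(\gamma)$. Let $V'$ be the union of $g(V_\gamma)$, $g(\gamma)$ and the region above $g(\gamma)$. This open set has boundary $g(K)$, and near $K$ the map $g$ sends $V$ onto $V'$. By exactness, $V'$ and $V$ have equal areas.

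If $g(K)$ met $V$, then, being a connected subset of $P$, it would miss $P^-$ and lie in $V$. The connected complement of $V$ would then miss $\overline{V'}$, so $V'$ would have smaller area than $V$. Therefore $g(K)\cap V=\emptyset$, and so $V\subset V'$. Equality of areas gives $\overline V=\overline{V'}$, and (\ref{front}) follows.

Applying (\ref{front}) to $F^{\pm1}$ gives $F(K)=K$ and $F(K')=K'$. Now use induction on the length of $b$. By Lemma~\ref{l:ext}, $S_b$ is defined near $K$ and homotopic to the inclusion, so (\ref{front}) applies to it. Thus $K'$ is saturated, contrary to $\Phi\notin\cN$. This proves the claim, so $f$ connects $U$ to every neighbourhood of $\gamma^+$.

If $A$ persists, take $f=\Phi$. In general, exactness gives $\Phi=\Psi_G\circ\Phi_*$ near $\partial A$, with a small function $G$. Cutting off $G$ near $\partial A$ yields an exact admissible map $f$. Taking $\gamma^-\cup\gamma^+=\partial D$, we get an $f$-orbit from $\cE^-$ to $\cE^+$. Consider its segment from the last visit to $\cE^-$ before the first visit to $\cE^+$, up to that first visit. As $\cE_0$ is small, $f(\cE_0\cap\cE^-)\subset\cE^-$. So no step of this segment begins in $\cE_0$, and it is an orbit segment of $\Phi$. The opposite direction is symmetric.
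\end{proof}

\section{Transport at small scales}\label{s:trans}

From now on $f=\hat\Phi$, and $\cG$ is the set of finite compositions of the maps $S_b^{\pm1}$. Its elements preserve every saturated set. Local computations are made in the charts of a fixed finite $C^2$-atlas of $A$, away from their boundaries.

We say that $\Phi$ has \emph{property} [T] if there are $c>0$ and $\kappa\ge4$ such that, for every $\nu>0$ and all $\delta<\delta(\nu)$, the following holds. Let $x$ belong to a saturated set, and let
$$\delta^3\le|x-x'|\le\delta^2,\qquad |y-x|\le\delta^\kappa,\qquad |y'-x'|\le\delta^\kappa .$$
Then some $h\in\cG$ is defined on the $\delta$-ball about $x$ and satisfies
$$\|Dh-I\|\le\delta^c\ \text{ on this ball},\qquad |h(x)-y|\le\delta^\nu,\qquad |h(x')-y'|\le\delta^\nu .$$
It is essential that $\kappa$ does not depend on $\nu$.

\begin{theorem}\label{t:det}
A map with property {\rm[T]} does not belong to $\cN$.
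\end{theorem}

We assume [T] for the rest of this section.

\subsection{Saturated sets are open}

Let $x$ lie in a saturated set $K$, and let $y$ be close to $x$. Put $\delta_0=|x-y|^{1/\kappa}$, $\delta_{j+1}=\delta_j^2$ and $x_0=x$. Apply [T] at $x_j$ with $\delta=\delta_j$, $\nu=2\kappa$ and the target $y$, ignoring the second point. We get maps $h_j$ and points $x_{j+1}=h_j(x_j)\in K$ with $|x_{j+1}-y|\le\delta_{j+1}^\kappa$. Hence $y\in K$. So $K$ is open and closed, and $K=A$. This proves Theorem~\ref{t:det} when $D\ne A$.

Now let $D=A$. By Lemmas~\ref{l:ext} and~\ref{l:hol}, $\cG$ is a group of volume-preserving diffeomorphisms of $A$. The maps $g_j=h_j\circ\dots\circ h_0$ satisfy $\|Dg_j-I\|\le C\delta_0^c$ on the $\delta_j/2$-ball about $x$. Since $\sum\delta_j^c$ converges, $Dg_j(x)$ has a limit $\Theta_{xy}$, and $\Theta_{xy}\to I$ uniformly as $|x-y|\to0$. For small $r$ choose $j$ with $\delta_j^4<r\le\delta_j^2$. Then $|g_j(x)-y|=o(r)$, and therefore
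\begin{equation}\label{blow}
r^{-1}\big(g_j(x+rv)-y\big)\longrightarrow\Theta_{xy}v\qquad(r\to0),
\end{equation}
in $C^1$ on bounded sets of $v$.

\subsection{Invariant measures}

\begin{lemma}\label{l:erg}
The group $\cG$ is ergodic for the volume. If it preserves a non-zero finite measure $\mu$ on the projective bundle $\mathbb PTA$, then there are probability measures $\mu_x$ on $\mathbb PT_xA$, defined for every $x$, such that $Dg_*\mu_x=\mu_{g(x)}$ for $g\in\cG$, and $(\Theta_{xy})_*\mu_x=\mu_y$ for $y$ near $x$.
\end{lemma}

\begin{proof}
Say that $\mu$ has density $\mu_x$ at $x$ if the image of $r^{-m}\mu$ under $(z,\xi)\mapsto((z-x)/r,\xi)$ converges vaguely to $\mathrm{Leb}\otimes\mu_x$ as $r\to0$. By Lebesgue's theorem, a finite density exists at almost every point. By invariance and (\ref{blow}), a density at $x$ gives a density at every nearby $y$, equal to a positive multiple of $(\Theta_{xy})_*\mu_x$.

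As $A$ is connected, densities exist everywhere, and either all or none of them vanish. The projection of $\mu$ to $A$ has no singular part, since that would have infinite density somewhere. So the densities do not vanish, and we normalise them. Their equivariance under $\cG$ follows from the definition.

The same argument applies to the volume restricted to an invariant set. Its density vanishes everywhere or nowhere, so the set has zero or full volume.
\end{proof}

\begin{lemma}\label{l:proj}
The group $\cG$ preserves no non-zero finite measure on $\mathbb PTA$.
\end{lemma}

\begin{proof}
Suppose it does. We begin with Furstenberg's argument \cite{Fu}. Among the subspaces $\Pi\subset T_xA$ with $\mu_x(\mathbb P\Pi)>0$, take those of least dimension. Their pairwise intersections are null, so the maximal mass is attained by finitely many of them. These finite families are respected by $\cG$ and by the maps $\Theta_{xy}$. Hence the corresponding pairs $(x,\Pi)$ form a finite covering of $A$. Let $\tilde A$ be one of its components and $\cG_0$ the stabiliser of $\tilde A$. For small $\delta$, the maps $h$ in [T] preserve each local sheet over $x$, so they belong to $\cG_0$.

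The products $\|Dg|_\Pi\|\,\|(Dg|_\Pi)^{-1}\|$ are bounded over $g\in\cG_0$ and $(x,\Pi)\in\tilde A$. Otherwise we pass to a subsequence along which the base points converge, and compose with maps $\Theta$. This gives linear maps between two fixed subspaces $\Pi,\Pi'$ that carry one restricted measure to the other and, after normalisation, tend to a non-zero singular map. The kernel of this map is null, so its image has positive mass. That contradicts the minimality of the dimension.

Call a path $(x(t),\Pi(t))$ in $\tilde A$ \emph{horizontal} if $x(t)$ is $C^1$ and $\dot x\in\Pi$. The group $\cG_0$ preserves this class of paths. By Peano's theorem, for small $\delta$ there is a horizontal path $\gamma$ of length $\delta^{5/2}$ whose ends $x,x'$ are at distance at least $\delta^{5/2}/2$. There are two cases.

\emph{Case 1: the norms $\|Dg|_\Pi\|$ are bounded.} Then the supremum over $g\in\cG_0$ of the distance between the ends of $g(\gamma)$ is of order $\delta^{5/2}$. Choose an image that attains it up to $\delta^{\kappa+1}$. Property [T], with $\nu=\kappa+1$, moves its ends apart by an amount of order $\delta^\kappa$. This is a contradiction.

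\emph{Case 2: these norms are unbounded.} Passing to inverses, we find elements of $\cG_0$ that contract $\Pi$ arbitrarily strongly, each on some open subset of $\tilde A$. Compose a bounded number of the maps $g_j$ constructed above, along a chain of nearby points. In this way any point of $\tilde A$ can be brought into any open set, with a uniformly bounded derivative at that point. By compactness there are $\rho>0$ and finitely many elements of $\cG_0$ such that, on each $\rho$-ball of $\tilde A$, one of them contracts $\Pi$ by the factor $1/2$. Let $R_0$ be a common Lipschitz constant for them.

Let $l$ be the least integer with $2^{-l}\le\delta^\kappa$. Fix $\nu$ so large that $R_0^l\delta^\nu\le\delta^{\kappa+1}$ for all small $\delta$. Let $g$ be the composition of $l$ of these elements, each chosen to contract $\Pi$ on the $\rho$-ball about the current image of the initial point of $\gamma$.

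Take any $y'$ with $|y'-x'|\le\delta^\kappa$, and apply [T] with $y=x$. The horizontal path $h(\gamma)$ has length $O(\delta^{5/2})$. It begins within $\delta^\nu$ of the initial point of $\gamma$, on the same sheet, and ends within $\delta^\nu$ of $y'$. Its successive images stay in the chosen $\rho$-balls, so $g$ shortens it by the factor $2^{-l}$. Hence $|g(y')-g(x)|\le C\delta^{\kappa+1}$. Thus $g$ maps a ball of radius $\delta^\kappa$ into a ball of radius $C\delta^{\kappa+1}$, which contradicts the preservation of volume.
\end{proof}

\subsection{Robustness}

The following lemma completes the proof of Theorem~\ref{t:det}.

\begin{lemma}\label{l:stable}
No map close enough to $\Phi$ has a saturated set of positive volume other than $A$.
\end{lemma}

\begin{proof}
Suppose that maps $\Phi_n\to\Phi$ have such sets. Let $\omega$ be the volume associated with $\Phi$. Centre and normalise the indicator functions of these sets to get $\psi_n\in L^2(\omega)$ of mean zero and norm one. Each $g\in\cG$ is a $C^1$-limit of diffeomorphisms $g_n$ with $\psi_n\circ g_n=\psi_n$. So every weak limit of $\psi_n$ is $\cG$-invariant. By ergodicity, $\psi_n\to0$ weakly.

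Give $A$ a compatible smooth structure. By G\'erard's theorem \cite{Ge}, along a subsequence there is a non-zero finite measure on the cosphere bundle with the following property: for each classical pseudodifferential operator $\mathsf P$ of order zero, $\langle\mathsf P\psi_n,\psi_n\rangle$ tends to the integral of its principal symbol. For a continuous vector field $X$, a continuous positive definite quadratic form $a$ on $T^*A$, and a continuous volume $\omega'$, put
$$\mathcal J_n(X,a,\omega')=\sup_{u\in H^1(A)}\int\big(2\psi_n\,du(X)-a(du)-u^2\big)\,\omega' .$$
For smooth data, solving the Euler--Lagrange equation gives
$$\mathcal J_n=\langle X(\Delta+1)^{-1}X^*\psi_n,\psi_n\rangle_{L^2(\omega')},$$
where $\Delta\geq0$ is the Laplacian defined by $a$ and $\omega'$. Consequently there is a non-zero finite measure $\mu$ on $\mathbb PT^*A$ such that
$$\mathcal J_n(X,a,\omega')\longrightarrow\int\frac{\xi(X)^2}{a(\xi)}\,\frac{\omega'}{\omega}\,d\mu .$$
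The supremum can be restricted to a ball in $H^1$, so the $\mathcal J_n$ are equicontinuous in the uniform norm of the data. Hence this limit holds for continuous data too.

A change of variables gives $\mathcal J_n(X,a,\omega)=\mathcal J_n(g_{n*}X,g_{n*}a,g_{n*}\omega)$. In the limit, $\mu$ and its image under $g$ give the same integral to each function $\xi(X)^2/a(\xi)$. Replace $a$ by $a+\sum t_i\,\xi(X_i)^2$ and differentiate in the $t_i$. We get the same conclusion for all products of such functions with a fixed $a$. By the Stone--Weierstrass theorem these span a dense subspace of $C(\mathbb PT^*A)$. So $\mu$ is $\cG$-invariant. Since $\Omega$ identifies $T^*A$ with $TA$ equivariantly, this contradicts Lemma~\ref{l:proj}.
\end{proof}

\section{Random analytic perturbations}\label{s:rand}

Fix a Lipschitz family $(\Phi_s)_{s\in[0,1]^\ell}$ in $\cV$. Take $\eta>0$ such that $\Psi_H\circ\Phi_s\in\cV$ whenever $\|H\|\le2\eta$. Let $f_{s,H}$ be the cut-off of this map, as in Section~\ref{s:codes}. By Section~\ref{s:shad} and Theorem~\ref{t:det}, the main theorem follows from the next one.

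\begin{theorem}\label{t:rand}
For almost every $H$ with $\|H\|\le\eta$, the map $\Psi_H\circ\Phi_s$ has property {\rm[T]} for all $s$.
\end{theorem}

We construct $2^{nk}$ maps close to the identity. Almost any collection of $2q$ of them can be perturbed independently, at an analytic cost $e^{C_qn}$. The point is that $C_q$ does not depend on $k$, so the number of maps can be made to outweigh the cost.

\subsection{Loops and words}

Let $n\in L\mathbb N$ be large, and put $\sigma=e^{-n}$ and $T=4Ln$. A \emph{letter} is a code $b=\{t_0<\dots<t_n\}$ with $t_0=n$ and all gaps equal to $L$ or $2L$. There are $2^n$ letters. For $j=1,\dots,k$ put
$$a_j=\{-n-(j+3)L,\ -n\},\qquad g_{j,b}=S_b^{-1}\circ S_{a_j\cup b}\circ S_{a_j}^{-1}.$$
A \emph{word} is a sequence of $k$ letters $b_1,\dots,b_k$, together with the map $W=g_{k,b_k}\circ\dots\circ g_{1,b_1}$. The gap in $a_j$ records the position of a letter in the word. We always take $n$ large depending on $k$, so that all these codes lie in $[-T+L,T-L]$.

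\begin{lemma}\label{l:words}
There are $c_0,C_0>0$, independent of $k$, such that the following holds for large $n$. Let $\|H_*\|\le\eta$, and let $x_*$ lie in a saturated set of $f_{s_*,H_*}$. Then every word is defined whenever $|s-s_*|$, $\|H-H_*\|$ and $|x-x_*|$ are at most $4\sigma^{C_0}$. On this domain it is $\sigma^{-C_0}$-Lipschitz in $(s,H)$, and
\begin{gather*}
|W(x)-x|+\|DW(x)-I\|\le\sigma^{c_0},\\
|W_{s_*,H_*+G}(x)-W_{s_*,H_*}(x)-\dot W_x(G)|\le\sigma^{-C_0}\|G\|^{1+\beta},
\end{gather*}
where $\dot W_x$ is linear and has norm at most $\sigma^{-C_0}$.
\end{lemma}

\begin{proof}
Let $x$ be any point of the saturated set. Let $z^-$ be the $a_j$-orbit ending at $x$, let $z$ be the $(a_j\cup b)$-orbit with the same start as $z^-$, and let $z^+$ be the $b$-orbit with the same end as $z$. Then $z^+$ starts at $x^+=g_{j,b}(x)$. By Lemma~\ref{l:close}, consecutive points in the chain $x,z^-_0,z_0,z_0^+,x^+$ lie alternately on local stable and unstable leaves, at distance $O(\lambda^n)$. Also
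$$Dg_{j,b}(x)=\cH^u_{z_0^+x^+}\,\cH^s_{z_0z_0^+}\,\cH^u_{z_0^-z_0}\,\cH^s_{xz_0^-}.$$
By Lemma~\ref{l:hol} this is $I+O(\lambda^{cn})$.

By Lemma~\ref{l:crude}, $g_{j,b}$ has $C^{1+\beta}$-norm at most $\sigma^{-C}$, jointly in the point and the map, on a neighbourhood of size $\sigma^C$. On a neighbourhood of size $\sigma^{C'}$, its derivative in $x$ is therefore still $I+O(\lambda^{cn})$. Here $C,C'$ do not depend on $k$.

Now compose $k$ loops. All partial compositions have $x$-derivatives of norm at most $2$. So the chain rule bounds the derivative of $W$ with respect to the map by $2k\sigma^{-C}$, and its $C^{1+\beta}$-norm by $C(k)\sigma^{-3C}$. Finally, $f_{s,H}$ depends in $C^4$ smoothly on $H$ and in a Lipschitz way on $s$. Constants depending on $k$ are absorbed by taking $n$ large.
\end{proof}

We take $C_0$ so large that, on this domain, the coded orbits used in a word move by $o(1)$ at all times $|i|\le T$, as $n\to\infty$.

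\subsection{Independent perturbation of several words}

For $G=\sum a_J\zeta^J$, let $|G|_*=(\sum a_J^2(2R)^{2|J|})^{1/2}$. This is the Cameron--Martin norm of (\ref{gauss}): the standard deviation of a bounded linear functional of $H$ equals its supremum over $|G|_*\le1$.

\begin{lemma}\label{l:indep}
For each $q$ there is $C_q$, independent of $k$, such that the following holds for large $n$. In the setting of Lemma~\ref{l:words}, let $\sigma^{4C_0}\le|x_*'-x_*|\le\sigma^{C_0}$, and put $\dot W=(\dot W_{x_*},\dot W_{x_*'})$. Suppose that the words $W_1,\dots,W_{2q}$ have pairwise different letters at some position $j$. Then the map
$$G\mapsto\big(\dot W_1(G),\dots,\dot W_{2q}(G)\big)\in\R^{4qm}$$
has a right inverse of norm at most $\sigma^{-C_q}$ with respect to $|\cdot|_*$.
\end{lemma}

\begin{proof}
Evaluate each of the words at $x_*$ and at $x_*'$. Each of these $4q$ evaluations uses $3k$ coded orbits. List the points of all these orbits at the times $|i|\le T$, with repetitions. Select one evaluation, let $z$ be its orbit with code $a_j\cup b_j$, and mark the entry $w=z_{-n}$.

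\emph{Step 1: separation.} We claim that there are $C$ and $\rho\in(0,d_0/4)$, independent of $k,q,n$, and $\rho_k>0$, independent of $n$, such that:
\begin{itemize}
\item[(i)] at most $Ckq$ entries lie within $\rho$ of $w$;
\item[(ii)] at most $Cq$ entries lie within $\rho_k$ of $w$;
\item[(iii)] no unmarked entry lies within $\sigma^C$ of $w$.
\end{itemize}
A coded orbit is farther than $0.9d_0$ from $A$ at the times of its code. It is closer than $0.1d_0$ to $A$ at times more than $L_0$ away from its code. So, as long as two coded orbits stay $d_0/2$-close, each excursion of one is matched by an excursion of the other, with a time error at most $L_0$.

Let $z'_u$ be an entry within $\rho$ of $w$, and let $b'$ be the code of $z'$. For small $\rho$, the two orbits stay $d_0/2$-close for $3L$ steps in both directions. Thus $|u-t|\le L_0$ for some $t\in b'$. The excursion of $z$ at time $-n$ is at least $4L$ away from its other excursions, so $t$ has no neighbour in $b'$ within $2L$. Hence $t$ does not belong to a letter, and $t\in a_{j'}$ for some $j'$. This leaves at most $2(2L_0+1)$ entries per orbit, and proves (i).

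If the distance is less than a suitable $\rho_k$, the orbits stay close for $(k+4)L$ steps. Then $t-(j+3)L\in b'$, which forces $t=-n$ and $j'=j$. Only $8q$ orbits in the list have codes containing $a_j$. This proves (ii).

If the distance is less than $\sigma^C$, with $C$ large, the orbits stay close for $2T$ steps, so their codes coincide. Since the $j$-th letters are different, $z'$ is either $z$ itself or the corresponding orbit in the other evaluation of the same word.

Suppose $u=-n$. Then $z'$ is that other orbit. By Lemmas~\ref{l:crude} and~\ref{l:words}, the starting points of $z,z'$ are at distance at least $\sigma^{C'}$, with $C'$ independent of $k$. The starting point is an $e^{O(T)}$-Lipschitz function of the point at time $-n$. This is a contradiction for large $C$.

So $0<|u+n|\le L_0$, and $|z_u-z_{-n}|=o(1)$. Then $z$ returns to within $o(1)$ of $w$ after each multiple of $|u+n|$ up to $2L_0$. One of these multiples lies in $(L_0,2L_0]$, and at that time $z$ is near $A$. This contradiction proves (iii).

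\emph{Step 2: interpolation.} Write $\zeta_y=\mathsf m(y)\in\R^N$, with $\mathsf m$ from (\ref{var}) at $H=H_*$. Let $R_1$ exceed the diameter of a neighbourhood of $\Lambda$. For $e\in T_{\zeta_w}M$ and an integer $p$ put
$$G(\zeta)=\langle e,\zeta-\zeta_w\rangle\Big(1-\frac{|\zeta-\zeta_w|^2}{R_1^2}\Big)^{pn}\prod_y\frac{|\zeta-\zeta_y|^2}{|\zeta_w-\zeta_y|^2},$$
where $y$ runs over the unmarked entries within $\rho$ of $w$. Then $dG(\zeta_w)=e$, and $dG(\zeta_y)=0$ for these $y$.

By (i)--(iii), the last product is a polynomial of degree $O(kq)$, with coefficients bounded by $C(k,q)\sigma^{-C_q'}$. The exponent $C_q'$ is independent of $k$, because only $Cq$ of the distances in the denominators can be smaller than a constant depending on $k$.

Let $\varphi$ be the derivative of $f_{s_*,H}$ at $H_*$ in the direction $G$. By (\ref{var}), its value at the preimage of $w$ is an invertible linear function of $e$, and it vanishes at the preimages of the entries $y$. Its values at the preimages of all other entries, and its $C^4(Z)$-norm, are at most
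$$C(k,q,p)\,n^5\sigma^{cp-C_q'}|e|,$$
where $c>0$ depends only on $\rho$ and $R_1$.

Now apply (\ref{first}) to every factor of every word. The marked entry contributes to the selected evaluation only. Its contribution is a surjective linear function of $e$, with a right inverse of norm at most $\sigma^{-C}$. All the other contributions, to all the evaluations, add up to at most $C(k,q,p)\,n^6\sigma^{cp-C_q'-C}|e|$. Here $C$ is independent of $k$, since complete loops have derivatives close to $I$. Fix $p$ with $cp>C_q'+2C$. It depends on $q$ but not on $k$.

Do this for each of the $4q$ evaluations. We get a linear map from $\R^{4qm}$ to polynomials whose composition with the map in the statement is $I+o(1)$. The norm $\sum|a_J|(2R)^{|J|}$ is submultiplicative and dominates $|\cdot|_*$. So our linear map has norm at most $C(k,q)\,C^{pn}\sigma^{-C_q'-C}$. For large $n$ this gives the required bound, with $C_q$ independent of $k$.
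\end{proof}

\subsection{Proof of Theorem~\ref{t:rand}}

Fix an even $q$ with $q\beta/6\ge2(\ell+4m)+1$, and put $\kappa_1=(36m+6)\max(C_0,C_q)/\beta$.

\begin{lemma}\label{l:step}
For every $\nu_1>\kappa_1$ and almost every $H$ with $\|H\|\le\eta$, the following holds for all large $n\in L\mathbb N$ and all powers of two $r\in[\sigma^{\nu_1},\sigma^{\kappa_1}]$. Let $s\in[0,1]^\ell$, let $x$ lie in a saturated set of $f_{s,H}$, let $\sigma^{4C_0}\le|x-x'|\le\sigma^{C_0}$, and let $v\in\R^{2m}$, $|v|\le r$. Then some $h\in\cG$ satisfies $\|Dh-I\|<3\sigma^{c_0}$ on the closed $\sigma^{C_0}$-ball about $x$, and
$$\big|(h(x),h(x'))-(x,x')-v\big|<r/2 .$$
\end{lemma}

\begin{proof}
Take words of length $k$, where $k\ln2>6mq\nu_1$. Fix $n$ and $r$. Cover the possible values of $(s,x,x',v)$ by $O(r^{-2(\ell+4m)})$ compact cells of diameter $r^2$. The set of $H$ for which the assertion fails somewhere in a given cell is closed. Indeed, belonging to a saturated set is a closed condition, and the existence of $h$ is an open one. We show that this set has probability $O(r^{q\beta/6})$. The sum over all cells, $r$ and $n$ then converges, and the Borel--Cantelli lemma applies.

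\emph{Linearisation.} Put $\tau=r^{1-\beta/3}$ and $\theta=r^{\beta/(36m+6)}$. Then $\theta\le\min(\sigma^{C_0},\sigma^{C_q})$. Write $H=H_0+\tau H_1$, where $H_1$ and $(1-\tau^2)^{-1/2}H_0$ are independent copies of (\ref{gauss}). The event $\|H_1\|>\theta^{-1}$ has probability smaller than any power of $r$, so we may discard it.

Fix $H_0$. If no $H_1$ with $\|H_1\|\le\theta^{-1}$ produces a failure in the cell, there is nothing to estimate. Otherwise fix one failure $(H_*,s_*,x_*,x_*',v_*)$, and apply Lemmas~\ref{l:words} and~\ref{l:indep} there. For all $\|H_1\|\le\theta^{-1}$ and all points of the cell,
\begin{equation}\label{lin}
(W(x),W(x'))=X_W+o(r),\qquad X_W=X_W^0+\tau\dot W(H_1),
\end{equation}
where the vectors $X_W^0$ are bounded and independent of $H_1$. Indeed, the error is at most
$$C\theta^{-1}\big(r^2+(\tau/\theta)^{1+\beta}\big)\le C\theta^{-3}r^{1+\beta/3}=o(r).$$

By the pigeonhole principle there is a set $\mathcal W$, containing a proportion at least $c\tau^{2m}$ of all words, whose vectors $X_W^0$ lie in one ball of radius $\tau$. Let $\phi$ be the indicator of the ball $|u|\le r/8$ in $\R^{2m}$, divided by its volume. Define
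$$\mathcal I(v)=\frac1{|\mathcal W|^2}\sum_{W,W'\in\mathcal W}\phi(X_W-X_{W'}-v).$$
If $\mathcal I(v_*)>0$, take a pair $W,W'$ that contributes to the sum. By (\ref{lin}) and Lemma~\ref{l:words}, the map $h=(W')^{-1}\circ W$ has the required properties throughout the cell. So a failure forces $\mathcal I(v_*)=0$.

On the other hand, for $\|H_1\|\le\theta^{-1}$ all the $X_W$, $W\in\mathcal W$, lie in a ball of radius $2\tau\theta^{-2}$. Divide it into cubes of diameter $r/8$, and count the pairs in a common cube by the Cauchy--Schwarz inequality. We get $\mathcal I(0)\ge c(\theta^2/\tau)^{2m}$. Thus a failure implies
\begin{equation}\label{dev}
\mathcal I(0)-\mathcal I(v_*)\ge c\,(\theta^2/\tau)^{2m}.
\end{equation}

\emph{The moment bound.} The $q$-th moment of $\mathcal I(0)-\mathcal I(v_*)$ with respect to $H_1$ is the average, over $(W_1,W_1',\dots,W_q,W_q')\in\mathcal W^{2q}$, of
\begin{equation}\label{mom}
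\mathbb E\prod_{i=1}^q\big[\phi(\Delta_i)-\phi(\Delta_i-v_*)\big],\qquad\Delta_i=X_{W_i}-X_{W_i'} .
\end{equation}

Suppose the $2q$ words have pairwise different letters at some position. By Lemma~\ref{l:indep}, $(\Delta_1,\dots,\Delta_q)$ is a Gaussian vector in $\R^{2mq}$ with covariance at least $(\tau\theta)^2I$. The derivatives of order $q$ of its density are therefore at most $C(\tau\theta)^{-(2m+1)q}$. By a change of variables, transfer the $q$ differences in (\ref{mom}) from $\phi$ to the density. Since $\int\phi=1$, this bounds (\ref{mom}) by $Cr^q(\tau\theta)^{-(2m+1)q}$.

In the remaining tuples, two letters coincide at every position. They form a proportion at most $C\tau^{-4mq}(2q^22^{-n})^k$ of $\mathcal W^{2q}$, and for each of them (\ref{mom}) is at most $Cr^{-2mq}$. As $\tau\ge r\ge e^{-\nu_1n}$, the choice of $k$ makes their total contribution less than $1$ for large $n$. This is smaller than the previous bound.

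By Markov's inequality, the probability of (\ref{dev}) is at most
$$C\Big[(\tau/\theta^2)^{2m}\,r\,(\tau\theta)^{-2m-1}\Big]^q=C\big(r\tau^{-1}\theta^{-6m-1}\big)^q=Cr^{q\beta/6}.$$
This bound is uniform in $H_0$, so we may integrate over $H_0$.
\end{proof}

Take $H$ for which Lemma~\ref{l:step} holds for all integers $\nu_1>\kappa_1$. Fix $\kappa\ge4$ with $\kappa C_0>\kappa_1$. Given $\nu>\kappa$, take $\nu_1>\nu C_0$. Given a small $\delta$, take the largest $n\in L\mathbb N$ with $\sigma^{C_0}\ge2\delta$.

Let $x,x',y,y'$ be as in [T]. Apply Lemma~\ref{l:step} with $v=(y-x,y'-x')$ and $r$ comparable to $\delta^\kappa$. Apply it again to the image pair and the remaining error, with $r/2$, and so on. The first point stays in the saturated set, and the distance between the two points stays in $[\delta^3/2,2\delta^2]$. After $O(n)$ steps the error is less than $\delta^\nu$. The composition $h$ of these steps is defined on the $\delta$-ball about $x$, and there
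$$\|Dh-I\|=O(n\sigma^{c_0})\le\delta^{c_0/(2C_0)}.$$
This is property [T]. Theorem~\ref{t:rand}, and with it Theorem~\ref{main}, is proved. \hfill$\Box$

\end{document}
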